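\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ov}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\sP}{\mathsf P}
\newcommand{\cn}{\mathsf c_n}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quasiparticle decay in two dimensions]{Rate of quasiparticle decay in the weakly coupled two-dimensional Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the half-filled Hubbard model on the square lattice, in thermal equilibrium at an arbitrary positive temperature and with a small coupling $\la$. We prove that on times of order $\la^{-2}$ the Green function decays exponentially, at the rate given by Fermi's golden rule, and that the correlations of the phase space density follow the linearized quantum Boltzmann equation. Both statements hold on every bounded interval of kinetic times. The dispersive hypothesis used in earlier derivations is false in two dimensions, and we replace it by smoothing estimates for pairs and triples of particles.
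\end{abstract}

\maketitle

\section{Introduction and result}\label{sec:intro}

A particle added to an interacting Fermi gas loses its phase coherence by colliding with the other particles. For a weak interaction of strength $\la$, kinetic theory predicts that this happens exponentially in time, at a rate $\la^2$ times the collision frequency. It also predicts that fluctuations of the momentum distribution relax according to the linearized Boltzmann equation. Deriving these irreversible laws from the Hamiltonian dynamics is the problem posed by Lukkarinen and Spohn in \cite{ls1}, where the second prediction is singled out as considerably harder than the first.

The analogue of the first prediction for the classical nonlinear Schr\"odinger equation on $\Z^d$ was proved in \cite{ls2}. For spinless fermions it was recently proved by Madsen, Nam, Spohn and Tran \cite{mnst}. Both results require $d\ge4$ and a short kinetic time. Long kinetic times have been reached for classical hard spheres in equilibrium \cite{bgss} and for classical waves in a large box \cite{dh}. For the Hubbard model, the kinetic equation was derived formally in \cite{flms}.

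The works \cite{ls2,mnst} assume that the free propagator $u_t$ satisfies $\sum_x|u_t(x)|^3\le C\langle t\rangle^{-1-\delta}$. In two dimensions this fails for every finite-range hopping. Indeed, $u_t$ has unit $\ell^2$ norm and is concentrated on $O(t^2)$ sites, so that $\sum_x|u_t(x)|^3\ge c/t$ for large $t$.

Here we prove both predictions in two dimensions, for all kinetic times, for the half-filled Hubbard model
\begin{equation}\label{ham}
H=-\sum_{|x-y|=1}\sum_{\sigma=\uparrow,\downarrow}c^*_{x\sigma}c_{y\sigma}
+\la\sum_{x\in\Z^2}\big(c^*_{x\uparrow}c_{x\uparrow}-\tfrac12\big)\big(c^*_{x\downarrow}c_{x\downarrow}-\tfrac12\big).
\end{equation}
Let $\alpha_t$ be its Heisenberg dynamics in infinite volume. Fix $0\le\beta<\infty$, and let $\om=\om_\la$ be any limit point of the Gibbs states at inverse temperature $\beta$ in periodic boxes whose side is a multiple of four. We take $\la>0$; for $\la<0$ the proof is the same.

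The dispersion relation and the Fermi function are
\[
\ve(k)=-2\cos k^1-2\cos k^2,\qquad \rho(k)=\frac1{1+e^{\beta\ve(k)}},\qquad \bar\rho=1-\rho .
\]
Every two-dimensional momentum integral includes a factor $(2\pi)^{-2}$. In a collision we put $k_4=k_1+k_2-k_3$, $\rho_j=\rho(k_j)$ and
\[
\Omega=\ve(k_1)+\ve(k_2)-\ve(k_3)-\ve(k_4),
\]
and $\delta(\Omega)$ means the limit of $\pi^{-1}\eta/(\Omega^2+\eta^2)$ as $\eta\downarrow0$. The second order self-energy is
\begin{equation}\label{sigma}
\Sigma(k_1)=\int_0^\infty d\tau\int dk_2\,dk_3\,e^{i\tau\Omega}
\big(\rho_2\bar\rho_3\bar\rho_4+\bar\rho_2\rho_3\rho_4\big).
\end{equation}
We will see that $\Sigma$ is continuous and that $\Re\Sigma>0$. With $c^*_\sigma(g)=\sum_xg(x)c^*_{x\sigma}$, translation invariance defines the Green function $\mc G_\la$ through
\[
\om\big(\alpha_t(c^*_\sigma(f))^*\,c^*_\sigma(g)\big)=\int dk\,\ov{\hat f(k)}\,\hat g(k)\,\mc G_\la(k,t).
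\]

\begin{theorem}\label{thm:green}
For every $0\le\beta<\infty$ and every $T>0$,
\[
\lim_{\la\to0}\ \sup_{0\le t\le T/\la^2}
\big\|\mc G_\la(\cdot,t)-\bar\rho\,e^{-it\ve-\la^2t\Sigma}\big\|_{L^\infty(\T^2)}=0 .
\]
\end{theorem}

To state the second result, let $\mc K$ be the space of pairs $\varphi=(\varphi_\uparrow,\varphi_\downarrow)$ of functions in $L^2(\T^2,\rho\bar\rho\,dk)$. The linearized collision operator $\mc C$ is defined on smooth functions by
\begin{equation}\label{coll}
\begin{split}
\langle\psi,\mc C\varphi\rangle_{\mc K}&=\pi\int dk_1dk_2dk_3\,\delta(\Omega)\,\rho_1\rho_2\bar\rho_3\bar\rho_4\,\ov{\Delta\psi}\,\Delta\varphi,\\
\Delta\varphi&=\varphi_\uparrow(k_1)+\varphi_\downarrow(k_2)-\varphi_\uparrow(k_3)-\varphi_\downarrow(k_4).
\end{split}
\end{equation}
We will see that it extends to a bounded nonnegative operator. For $F_\uparrow,F_\downarrow\in C_c^\infty(\R^2\times\T^2)$, and with $c^*_\sigma(k)=\sum_xe^{ik\cdot x}c^*_{x\sigma}$, put
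\[
A_\la(F)=\la^2\sum_\sigma\int d\kappa\,dk\,F_\sigma(\kappa,k)\,
\big[c^*_\sigma(k+\la^2\kappa)c_\sigma(k)-\om\big(c^*_\sigma(k+\la^2\kappa)c_\sigma(k)\big)\big].
\]
This is the fluctuation of the Wigner function on the length scale $\la^{-2}$, and $\kappa$ is dual to the macroscopic position.

\begin{theorem}\label{thm:boltz}
For every $0\le\beta<\infty$, every $T>0$ and all $F,F'$ as above,
\[
\lim_{\la\to0}\om\big(\alpha_{\tau/\la^2}(A_\la(F))^*A_\la(F')\big)
=\int d\kappa\,\big\langle F(\kappa,\cdot),e^{-\tau(i\kappa\cdot\nabla\ve+\mc C)}F'(\kappa,\cdot)\big\rangle_{\mc K}
\]
uniformly in $0\le\tau\le T$.
\end{theorem}

The picture behind the proof is that a Heisenberg operator evolves like a branching process, in which each fermionic factor splits into three. The three new factors may recombine at once. As in the one-particle problem \cite{ey}, these immediate recollisions produce the damping. All other recollisions are negligible, because the factors move apart. We turn this picture into an approximation in the Hilbert space of the state $\om$. The weight of the terms of degree $n$ decays geometrically in $n$ at every kinetic time, and this is why $T$ is arbitrary.

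Two difficulties are specific to two dimensions. The interaction terms in which a single line joins two collisions have no integrable pointwise bound, and we obtain their decay by interpolation. Moreover, a pair whose total momentum lies on a coordinate axis disperses in one direction only, so that its scattering is not small in operator norm on the kinetic time scale. We show that this scattering is bounded, and that such pairs are almost never created. The boundedness uses half filling, where the thermal factor of the scattering vanishes at the one momentum at which a pair does not disperse at all. We do not treat other fillings or the nonlinear Boltzmann equation, and we give no rate of convergence.

Our tools are Kato smoothness \cite{kato}, a dyadic decomposition of the type used in \cite{ck}, and Wick polynomials of a non-Gaussian state \cite{lm,lp}. A related square root gain in the Dyson series of a random Schr\"odinger operator appears in \cite{bdh}. The invariance of the state is used to control the remainder, as in \cite{ls2,bgss,mnst}. The only many-body result that we import is Salmhofer's clustering theorem \cite{sal}.

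Section \ref{sec:not} fixes the notation, and Section \ref{sec:free} states the estimates on the free evolution. In Sections \ref{sec:model} and \ref{sec:known} we introduce the Wick polynomials and recall the clustering bounds. Section \ref{sec:apriori} contains an a priori estimate for the interacting dynamics. Recollisions are estimated in Section \ref{sec:recoll}, and the theorems are proved in Section \ref{sec:main}. The appendix contains the proof of the estimates of Section \ref{sec:free}.

\section{Notation and conventions}\label{sec:not}

Let $\mathfrak h=\ell^2(\Z^2)\otimes\mathbb C^4$. We call the index in $\mathbb C^4$ the flavor, and the factors of $\mathfrak h^{\otimes n}$ the legs. The antisymmetric subspace is $\F_n$, and $\sP$ is the projection onto it. We set
\[
e(p)=2\sin p^1+2\sin p^2,\qquad L_0=\sum_{j=1}^ne(p_j),\qquad U_\tau=e^{-i\tau L_0},
\]
and $u_\tau(x)$ is the convolution kernel of $e^{-i\tau e}$. For $q\in\T^2$, the symbols $|q|$ and $|q^\nu|$ denote distances to zero.

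A \emph{multiplier} is multiplication by a function of the momenta $p_1,\dots,p_n$. It may be a rectangular matrix in the flavors of a bounded number of legs. Flavors play no role in the estimates, which can be applied to each component. Multipliers commute with $U_\tau$.

For a set $S$ of two or three legs, the \emph{contact operator} $\Gamma_S$ restricts a function to the configurations in which the legs of $S$ are at the same site, and merges them into one leg. It has norm one. Its adjoint splits one leg, the \emph{parent}, into the legs of $S$. The other legs are \emph{spectators}. We write $\chi^{ij}_\delta$ for the indicator function of
\[
\{\min(|q^1|,|q^2|)\le\delta\},\qquad q=p_i+p_j .
\]

For a bounded operator $A$ on $\mathfrak h^{\otimes n}$ or $\F_n$ we define
\[
a_A(r)=\sup_{\|\Psi\|=1}\Big(\int_0^r\|AU_\tau\Psi\|^2d\tau\Big)^{1/2}.
\]
By duality, for every interval $I$,
\begin{equation}\label{dual}
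\Big\|\int_IU_{-\tau}A^*f(\tau)\,d\tau\Big\|\le a_A(|I|)\,\|f\|_{L^2(I)} .
\end{equation}

The time $T$ is fixed, and $\|\cdot\|_2$, $\|\cdot\|_\infty$ are the norms of vector-valued functions of time on $[0,T/\la^2]$. Constants $C$ may depend on $\beta$ and $T$. They are independent of $\la$ and, unless stated otherwise, of $n$. The symbol $\cn$ stands for a quantity of the form $(Cn)^{Cn}$.

\section{Estimates on the free evolution}\label{sec:free}

A splitting followed by a merging is described by
\[
K_\tau=\Gamma_SMU_\tau\Gamma_{S'}^*,
\]
where $S,S'$ are triples and $M$ is a smooth multiplier of the legs in $S\cup S'$. We call $|S\cap S'|$ the \emph{overlap}. The Fourier series of $M$ writes $K_\tau$ as a rapidly convergent sum of terms in which $M$ is a translation of the legs. For such a term, omit the free evolution of the legs outside $S\cup S'$ and the translations of the input and the output. Let $x'$ be the position of the parent and $x$ that of the merged leg. For overlaps $2$, $1$ and $0$, respectively, we then have
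\begin{align}
K_\tau&=U_\tau^{S'\setminus S}\;u_\tau(x-x'+y)u_\tau(x-x'+y')\;U_\tau^{S\setminus S'},\label{ov2}\\
K_\tau&=U_\tau^{S'\setminus S}\Gamma^*_{S'\setminus S}\;u_\tau(x-x'+y)\;\Gamma_{S\setminus S'}U_\tau^{S\setminus S'},\label{ov1}\\
K_\tau&=\big(U^{S'}_\tau\Gamma_{S'}^*\big)\otimes\big(\Gamma_SU^S_\tau\big).\label{ov0}
\end{align}
Here $y,y'\in\Z^2$ are fixed, and the superscripts indicate the legs that are evolved.

\begin{lemma}\label{lem:free}
In (i) and (ii), let $M$ be any multiplier with $\|M\|\le1$.

(i) If $S$ is a triple, then $a_{\Gamma_SM}(r)\le C\min(1,r^{1/2})$. If in addition the pair $\{i,j\}$ intersects $S$, then $a_{\Gamma_SM\chi_\delta^{ij}}(r)\le C\delta^{1/4}$.

(ii) Let $G=\Gamma_{ij}|p_i+p_j|^{1/2}M$ and $A=\Gamma_{ij}M(1-\chi_\delta^{ij})$. Then
\[
a_G(r)\le Cr^{1/4},\qquad a_A(r)^2\le C\min\big(r,\delta^{-1}\log(2+r)\big).
\]

(iii) The map $f\mapsto\int_0^\infty K_\tau f(\cdot-\tau)\,d\tau$ is bounded on $L^2(\R)$. If the overlap is at least one, the part $\tau\ge R\ge1$ of the integral has norm at most $CR^{-1/5}$. If the overlap is at least two, then $\|K_\tau\|\le C\langle\tau\rangle^{-5/4}$. These constants depend on $M$ through a fixed $C^m$ norm.
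\end{lemma}

The proof is in the appendix. The next lemma transfers these bounds to perturbed evolutions.

\begin{lemma}\label{lem:dyadic}
Let $\Psi(s)$ be continuous on $I=[0,\ell]$. Suppose that $b$ is nondecreasing and that
\[
\|\Psi(s)-U_{s-r}\Psi(r)\|\le b(s-r)\|f\|_{L^2(r,s)}\qquad\text{for }r<s.
\]
Then
\[
\|A\Psi\|_{L^2(I)}\le a_A(\ell)\|\Psi(0)\|+\|f\|_{L^2(I)}\sum_{j\ge1}a_A(2^{-j}\ell)\,b(2^{-j}\ell).
\]
\end{lemma}

\begin{proof}
Let $s_j$ be the left endpoint of the dyadic interval of length $2^{-j}\ell$ containing $s$, and put $\Psi^j(s)=U_{s-s_j}\Psi(s_j)$. Then $\Psi^j\to\Psi$. The difference $\Psi^j-\Psi^{j-1}$ vanishes on the left half $I'$ of each interval of generation $j-1$. On the right half it is the free evolution of a vector of norm at most $b(2^{-j}\ell)\|f\|_{L^2(I')}$. We apply the definition of $a_A$ on each right half, add the squares, and sum over $j$.
\end{proof}

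By \eqref{dual}, the lemma applies with $b=a_B$ to $\Psi(s)=\int_0^sU_{s-r}B^*f(r)\,dr$.

\section{The model}\label{sec:model}

\subsection{Hamiltonian}
We use the $SO(4)$ symmetry of the half-filled model \cite{yz}. Define self-adjoint fields $\phi^a_x$ by
\[
i^{-x^1-x^2}c_{x\uparrow}=\frac{\phi^1_x+i\phi^2_x}{\sqrt2},\qquad
i^{-x^1-x^2}c_{x\downarrow}=\frac{\phi^4_x+i\phi^3_x}{\sqrt2}.
\]
With indices $i=(x,a)$ they satisfy $\{\phi_i,\phi_j\}=\delta_{ij}$. The phase factor shifts the momentum to $p=k-(\frac\pi2,\frac\pi2)$, and $\ve(k)=e(p)$. The matrix $e_{ij}$ is antisymmetric, and
\[
H=\frac12\sum_{i,j}e_{ij}\phi_i\phi_j+\la\sum_x\phi^1_x\phi^2_x\phi^3_x\phi^4_x .
\]
The state $\om$ is invariant under $\alpha_t$, translations and $SO(4)$ rotations of the flavor. At $\la=0$ it is quasi-free, with $\om_0(\phi_i\phi_j)=w_{ij}$, where
\[
w=(1+e^{-\beta e})^{-1}=\tfrac12+\theta,\qquad \bar w=1-w=\tfrac12-\theta .
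\]
The function $\theta(p)$ is smooth and odd, and $w$ is bounded below by a positive constant.

Let $\mc H$ be the completion of the algebra for $\langle A,B\rangle=\om(A^*B)$. The Liouvillian $L$ is the self-adjoint operator on $\mc H$ with $e^{itL}A=\alpha_t(A)$. On local polynomials, $LA=[H,A]$.

\subsection{Observables}
Let $\xi_i$ be Grassmann variables, with left derivatives $\partial_i$. The linear map $\Op$ sends $\xi_{i_1}\cdots\xi_{i_n}$ to $\phi_{i_1}\cdots\phi_{i_n}$ when the indices are distinct. For Grassmann sources $\eta$ put $\mc W(\eta)=\log\om(e^{\eta\cdot\phi})$. Let $W$ be the even formal series in $\partial$ such that $We^{\eta\cdot\xi}=\mc W(\eta)e^{\eta\cdot\xi}$. Up to signs and factorials, its coefficients are the antisymmetrized truncated correlation functions of $\om$. The Wick polynomial with symbol $P$ is
\[
JP=\Op(e^{-W}P).
\]
By construction $\om(JP)=P|_{\xi=0}$, and $(JP)^*=JP^*$ for the involution that reverses products.

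We write a symbol of degree $n$ as $(n!)^{-1/2}\sum P(i_1,\dots,i_n)\xi_{i_1}\cdots\xi_{i_n}$, with $P$ antisymmetric, and identify it with the vector $(w^{1/2})^{\otimes n}P\in\F_n$. Scalar products and adjoints of symbols refer to this identification.

\section{Known results}\label{sec:known}

Theorem 1 of \cite{sal} gives $\la_0(\beta)>0$ such that, for $|\la|\le\la_0$, the truncated correlation functions of even order $m\ge4$ satisfy
\begin{equation}\label{cluster}
\sup_{i_1}\sum_{i_2,\dots,i_m}|\om^T(\phi_{i_1},\dots,\phi_{i_m})|\le C^mm!\,|\la| .
\end{equation}
They are totally antisymmetric, and those of odd order vanish. The bound is proved uniformly in the volume, so it holds for $\om$.

The two-point function has a power series in $\la$ that converges in the same norm, again uniformly in the volume \cite[Section 3]{sal}. By $SO(4)$ invariance it is a multiple of the identity in the flavor. The automorphism $\phi^1\mapsto-\phi^1$ then leaves it unchanged and reverses the sign of $\la$. Hence the first order term vanishes, and
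\begin{equation}\label{cov}
\sup_i\sum_j|\om(\phi_i\phi_j)-w_{ij}|\le C\la^2 .
\end{equation}

\begin{lemma}\label{lem:gram}
The map $J$ extends to a bounded operator from each $\F_n$ to $\mc H$. For $P,Q\in\bigoplus_{m\le n}\F_m$,
\[
|\langle JP,JQ\rangle-\langle P,Q\rangle|\le\cn\la\|P\|\|Q\| .
\]
\end{lemma}

\begin{proof}
The Baker--Campbell--Hausdorff formula gives
\[
\om(Je^{\eta\cdot\xi}\,Je^{\eta'\cdot\xi})
=\exp\big\{\mc W(\eta+\eta')-\mc W(\eta)-\mc W(\eta')+\tfrac12[\eta\cdot\phi,\eta'\cdot\phi]\big\}.
\]
Thus $\om(JP^*JQ)$ is a sum over the partitions of the legs of $P$ and $Q$ in which every block contains legs of both. A pair carries the kernel $\om(\phi_i\phi_j)$, and a larger block carries $\pm\om^T$. By the Schur test, each block is an operator from its $Q$-legs to its $P$-legs, bounded by the $\ell^1$ norm of its kernel. The pairings, with kernel $w$, add up to $\langle P,Q\rangle$. Every other term has a factor $\la$, by \eqref{cluster} and \eqref{cov}, and there are at most $\cn$ terms.
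\end{proof}

\section{The interacting evolution: a priori estimate}\label{sec:apriori}

\subsection{The Liouvillian on symbols}

\begin{lemma}\label{lem:gen}
For $P\in\F_n$ we have $LJP=J\mc LP$, where
\[
\mc L=L_0+\la(\V_++\V_0+\V_-)+\mc R .
\]
The operators $\V_\pm:\F_n\to\F_{n\pm2}$ and $\V_0:\F_n\to\F_n$ have the form
\begin{equation}\label{vertices}
\V_+=c_+\sP A_+^*,\qquad \V_-=c_-\sP A_-,\qquad \V_0=c_0\sP G_1^*G_2,
\end{equation}
with numbers $|c_\pm|,|c_0|\le Cn^2$. Here $A_\pm=\Gamma_{123}M_\pm$ for smooth multipliers $M_\pm$ of three legs, and $G_i=\Gamma_{12}|p_1+p_2|^{1/2}M_i$ for bounded multipliers $M_i$. The operator $\mc R$ does not raise the degree, and on $\F_n$
\begin{equation}\label{rest}
a_{\mc R}(r)\le\cn\la^2\min\big(r^{1/2},1+\la r^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
It is enough to consider finitely supported $P$, since all the operators are bounded on $\F_n$ and $L$ is closed.

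On $\Op$-symbols, left multiplication by $\phi_i$ acts as $\xi_i+\frac12\partial_i$. Right multiplication acts as $(\xi_i-\frac12\partial_i)(-1)^{\deg}$. Conjugation by $e^W$ leaves $\partial_i$ unchanged and replaces $\xi_i$ by $\xi_i+W_i$, where $W_i=[W,\xi_i]$ is a series in $\partial$. Therefore
\begin{equation}\label{genfull}
\mc L=\sum_{i,j}e_{ij}(\xi_i+W_i)\partial_j
+\la\sum_x\Big[\prod_{a=1}^4\big(\xi^a_x+W^a_x+\tfrac12\partial^a_x\big)
-\prod_{a=1}^4\big(\xi^a_x+W^a_x-\tfrac12\partial^a_x\big)\Big].
\end{equation}
Move all the variables $\xi$ to the left. The part containing no $\xi$ vanishes identically, because $(\mc LP)|_{\xi=0}=\om([H,JP])=0$ for all $P$. What remains of the first sum is $L_0$.

In the second sum, first replace $W_i$ by its free value $\sum_j\theta_{ij}\partial_j$. The bracket becomes $\prod_a(\xi^a+w\partial^a)-\prod_a(\xi^a-\bar w\partial^a)$. The reordering produces no contractions, since the four flavors are different. We define $\V_+$, $\V_0$, $\V_-$ as the terms with three, two and one factors $\xi$. Their derivatives carry, respectively, the multipliers
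\begin{equation}\label{weights}
w+\bar w=1,\qquad w_1w_2-\bar w_1\bar w_2=\theta(p_1)+\theta(p_2),\qquad w_1w_2w_3+\bar w_1\bar w_2\bar w_3 .
\end{equation}
Since $\theta$ is smooth and odd, $|\theta(p_1)+\theta(p_2)|\le C|p_1+p_2|$. This gives \eqref{vertices}; the identification in Section \ref{sec:model} only adds smooth factors $w^{\pm1/2}$.

The remaining terms form $\mc R$. Each contains one or two factors $\xi_x$, a factor $\partial_x$, and at least one correction to the free $W$. The terms in which all corrections are to the quadratic part of $W$ have norm at most $\cn\la^3$, by \eqref{cov}. The other terms contain a truncated function of order at least four. It enters either through $W_i$, with at least three derivatives, or through $\{W_i,\xi_j\}$, with at least two. So these terms contain at least three derivatives. By \eqref{cluster}, they are sums of translated triple contacts followed by bounded operators, with total weight at most $\cn\la^2$. Lemma \ref{lem:free}(i) now gives \eqref{rest}.
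\end{proof}

We compute the immediate recollision of one leg. In terms of symbols, $\V_+\xi^4_x=\xi^1_x\xi^2_x\xi^3_x$, and similarly for the other flavors. By \eqref{weights}, the operator $\int_0^\infty\V_-U_\tau\V_+U_{-\tau}\,d\tau$ acts on $\F_1$ as multiplication by
\begin{equation}\label{sigmap}
\Sigma(p)=\int_0^\infty d\tau\int dp_1dp_2\,\big(w_1w_2w_3+\bar w_1\bar w_2\bar w_3\big)\,e^{-i\tau(e(p_1)+e(p_2)+e(p_3)-e(p))},
\end{equation}
where $p_3=p-p_1-p_2$. After the shift from $p$ to $k$, and the substitution $p_3\mapsto-p_3$, this is \eqref{sigma}. It is continuous by Lemma \ref{lem:free}(iii).

The real part of \eqref{sigma} is $\pi$ times the value at $0$ of the density of $\Omega$ under a smooth positive measure. This density is continuous, since its Fourier transform is integrable. The points with $k_3=k_1$ and $\nabla\ve(k_2)\ne\nabla\ve(k_1)$ are regular points of $\{\Omega=0\}$. Hence $\Re\Sigma>0$.

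If $\V_-$ is replaced by $\V_+^*$, we obtain a function $\Sigma'$, given by \eqref{sigmap} with the weight $w_1w_2w_3/w(p)$. Since $\bar w/w=e^{-\beta e}$, the two weights differ by $\Omega$ times a smooth function. Such a term does not contribute to an integral against $\delta(\Omega)$, by dominated convergence. Therefore
\begin{equation}\label{optical}
\Re\Sigma'=\Re\Sigma .
\end{equation}

\subsection{Smoothing for the interacting dynamics}
For a unit vector $\psi\in\mc H$, let $\Phi_n(s)=(J|_{\F_n})^*e^{-isL}\psi$. By Lemma \ref{lem:gen},
\begin{equation}\label{hier}
i\dot\Phi_n=L_0\Phi_n+\la\V_+^*\Phi_{n+2}+\la\V_0^*\Phi_n+\la\V_-^*\Phi_{n-2}+(\mc R|_{\F_n})^*(\Phi_m)_{m\le n}.
\end{equation}
Define
\[
Z_n(h)=\sup_{\|\psi\|=1}\Big(\|A_+\Phi_n\|_{L^2(0,h/\la^2)}+\la^{1/2}\|G_1\Phi_n\|_{L^2(0,h/\la^2)}\Big),
\]
where a term is omitted if there are too few legs.

\begin{proposition}\label{prop:apriori}
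For every $n\ge1$ we have $\limsup_{\la\to0}Z_n(T)\le Cn^6$.
\end{proposition}

\begin{proof}
Let $h\le1$ and $n\le|\log\la|^{3/4}$. Then $\cn=\la^{-o(1)}$, and Lemma \ref{lem:gram} gives $\|\Phi_m(s)\|\le2$ for $m\le n+2$ and small $\la$. Let $A$ be $A_+$ or $\la^{1/2}G_1$. For $r\le\la^{-2}$ we have $a_A(r)\le C\min(1,r^{1/2})$. We apply $A$ to Duhamel's formula for \eqref{hier} and estimate each contribution in $L^2(0,h/\la^2)$.

The initial value contributes at most $C$.

The source $\la\V_+^*\Phi_{n+2}$ has $L^1$ norm at most $Cn^2h^{1/2}Z_{n+2}(h)$. By Minkowski's inequality, its contribution obeys the same bound.

The source $\la\V_0^*\Phi_n$ is $\ov{c_0}\,\sP(\la^{1/2}G_2)^*(\la^{1/2}G_1\Phi_n)$. Lemma \ref{lem:dyadic}, with $b(r)=C\la^{1/2}r^{1/4}$, bounds its contribution by $Cn^2h^{1/4}Z_n(h)$.

The source $\la\V_-^*\Phi_{n-2}$ is $\ov{c_-}\,\sP A_-^*(\la\Phi_{n-2})$, and $\la\Phi_{n-2}$ has $L^2$ norm at most $2$. If $A=A_+$, we write $\sP$ as an average of signed permutations and apply Lemma \ref{lem:free}(iii) to each of them. If $A=\la^{1/2}G_1$, we apply Lemma \ref{lem:dyadic} with $b=C$ and $a_A(r)\le C\la^{1/2}r^{1/4}$. In both cases the contribution is at most $Cn^2$.

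The last source contributes at most $\cn\la|\log\la|\le1$, by Lemma \ref{lem:dyadic} and \eqref{rest}. Altogether,
\begin{equation}\label{rec}
Z_n(h)\le C_0n^2\big(1+h^{1/2}Z_{n+2}(h)+h^{1/4}Z_n(h)\big).
\end{equation}

Since $e^{-isL}$ is unitary, the supremum defining $Z_n$ controls every time interval of the same length. In particular, $Z_n(mh)\le\sqrt m\,Z_n(h)$ for positive integers $m$. Now fix $n$ and put
\[
n_j=n+2j,\qquad h_j=c\,n^{-8}4^{-j},\qquad z_j=Z_{n_j}(h_j).
\]
Choose $c$, independently of $n$, so small that $C_0n_j^2h_j^{1/4}\le\frac12$ and $c^{1/4}\le\frac14$ for all $j$. Then \eqref{rec} yields
\[
z_j\le2C_0n_j^2+h_j^{1/4}Z_{n_{j+1}}(4h_{j+1})\le2C_0n_j^2+2^{-1-j/2}z_{j+1}.
\]
We iterate up to $j_*=\lceil|\log\la|^{2/3}\rceil$ and use the trivial bound $z_{j_*}\le C/\la$. The remainder is at most $C2^{-j_*^2/4}/\la$, which tends to zero. Hence $z_0\le Cn^2$ for small $\la$, and $Z_n(T)\le\lceil T/h_0\rceil^{1/2}z_0\le Cn^6$.
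\end{proof}

\section{Recollisions: estimate}\label{sec:recoll}

In this section $n$ is fixed and constants may depend on it. We consider families $\Psi=\Psi^\la$ of functions from $[0,T/\la^2]$ to $\mathfrak h^{\otimes n}$, and set
\[
[\Psi]=\|\Psi(0)\|+\sup_{r<s}\frac{\|\Psi(s)-U_{s-r}\Psi(r)\|}{\la\sqrt{s-r}} .
\]
Note that $\|\Psi\|_\infty\le C[\Psi]$. We call the family
\begin{itemize}
\item \emph{regular} if $[\Psi]$ is bounded as $\la\to0$;
\item \emph{diffuse} if $\lim_{\delta\to0}\limsup_{\la\to0}[\chi^{ij}_\delta\Psi]=0$ for every pair of legs;
\item \emph{outgoing} if, for every triple $S$ and every continuous multiplier $M$,
\[
\lim_{\la\to0}\ \sup_r\int_0^\infty\|\Gamma_SMU_\tau\Psi(r)\|^2d\tau=0 .
\]
\end{itemize}
These properties are preserved by sums, permutations of the legs, and continuous multipliers. By Lemma \ref{lem:free}(i) and density, it is enough to check the last one for translations $M$ when $\Psi$ is regular.

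\begin{lemma}\label{lem:pairs}
If $\Psi$ is regular and takes values in $\F_n$, then $\|\mc R\Psi\|_2\le C\la^2|\log\la|$. If $\Psi$ is regular and diffuse, then as $\la\to0$
\[
\sup_{\|M\|\le1}\la\|\Gamma_{ij}M\Psi\|_2\to0,\qquad\la^{1/2}\|G_2\Psi\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:dyadic}, with $b=1$ and the constant function $f=\la[\Psi]$, gives
\[
\|A\Psi\|_2\le C[\Psi]\sum_{j\ge0}a_A(2^{-j}T\la^{-2}).
\]
The first claim follows from \eqref{rest}. For the others we insert $1=\chi_\delta^{ij}+(1-\chi_\delta^{ij})$ and use Lemma \ref{lem:free}(ii). The second part contributes at most $C_\delta|\log\la|^{3/2}$ to either norm. The first contributes at most $C\la^{-1}[\chi_\delta^{ij}\Psi]$ to $\|\Gamma_{ij}M\Psi\|_2$, and at most $C\la^{-1/2}[\chi^{12}_\delta\Psi]$ to $\|G_2\Psi\|_2$. We let $\la\to0$ and then $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:branch}
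Let $\Psi$ be regular, with $n\ge1$ legs. If $n\ge3$, assume also that it is diffuse and outgoing. For a triple $S'$ and a smooth multiplier $M'$ of its legs, put
\[
\Xi(s)=\la\int_0^sU_{s-r}M'\Gamma_{S'}^*\Psi(r)\,dr .
\]
Then $\Xi$ is regular, diffuse and outgoing. Moreover, for a triple $S$ and a smooth multiplier $M$ of its legs,
\begin{equation}\label{markov}
\|\Gamma_SM\Xi-\la K\Psi\|_2\to0 .
\end{equation}
Here, with $K_\tau=\Gamma_SMM'U_\tau\Gamma^*_{S'}$,
\[
K=\int_0^\infty K_\tau U_{-\tau}\,d\tau\quad\text{if $S=S'$ or $n=2$},\qquad K=0\quad\text{otherwise}.
\]
\end{lemma}

\begin{proof}
By \eqref{dual} and Lemma \ref{lem:free}(i), $[\Xi]\le C\|\Psi\|_\infty$. For the same reason, $[\chi_\delta^{ij}\Xi]\le C\delta^{1/4}\|\Psi\|_\infty$ if $\{i,j\}$ intersects $S'$. If both $i$ and $j$ are spectators, then $n\ge3$ and $[\chi_\delta^{ij}\Xi]\le C\|\chi^{ij}_\delta\Psi\|_\infty$. Thus $\Xi$ is regular and diffuse.

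For the other two claims, Lemma \ref{lem:free}(iii) allows us to expand $M$ and $M'$ in translations and to treat each term separately. We must estimate
\[
X(v,s)=\Gamma_SMU_{v-s}\Xi(s)=\la\int_0^sK_{v-r}\Psi(r)\,dr,\qquad v\ge s .
\]
The outgoing property says that $\sup_s\|X(\cdot,s)\|_{L^2(s,\infty)}\to0$, while \eqref{markov} concerns $X(s,s)$.

\emph{Overlap zero.} Here $S$ consists of spectators, so $n\ge4$. By \eqref{ov0} and \eqref{dual},
\[
\|X(v,s)\|^2\le C\la^2\int_0^s\|\Gamma_SMU_{v-r}\Psi(r)\|^2dr .
\]
We integrate either over $v>s$ with $s$ fixed, or over $v=s\in[0,T/\la^2]$. In both cases the result is at most $CT\sup_r\int_0^\infty\|\Gamma_SMU_\tau\Psi(r)\|^2d\tau$. This tends to zero because $\Psi$ is outgoing.

\emph{Positive overlap.} Since $\la\|\Psi\|_2\le C$, the part of the integral with $v-r\ge R$ contributes at most $CR^{-1/5}$ to either $L^2$ norm. It is therefore enough to consider $v-r\le R$ for fixed $R$. On $v>s$ this part is supported in $v\le s+R$ and is bounded by $C_R\la$. This proves that $\Xi$ is outgoing.

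On $v=s$ we are left with $\la\int_0^{\min(R,s)}K_\tau\Psi(s-\tau)\,d\tau$. Suppose first that $S=S'$ or $n=2$, so that the overlap is at least two. By regularity, replacing $\Psi(s-\tau)$ by $U_{-\tau}\Psi(s)$ causes an error $O_R(\la)$ in $\|\cdot\|_2$. So does the interval $s\le R$. Since $\|K_\tau\|$ is integrable, \eqref{markov} follows on letting $R\to\infty$.

In the remaining cases $n\ge3$, and the overlap is one or two. For overlap one, \eqref{ov1} bounds $\|K_\tau f\|$ by a pair contact of $f$, preceded by a multiplier of norm one. For overlap two, \eqref{ov2} bounds it by a sum of such expressions, one for each value of $x-x'$, with total weight $\|u_\tau\|_{\ell^1}\le C_R$. In both cases the contribution tends to zero by Lemma \ref{lem:pairs}.
\end{proof}

\section{The branching approximation}\label{sec:main}

We now prove Theorems \ref{thm:green} and \ref{thm:boltz}. Let $n_0\in\{1,2\}$, and let $\Psi^0\in\F_{n_0}$ be a family of vectors, possibly depending on $\la$, with $\|\Psi^0\|\le1$. If $n_0=2$, we assume that the total momentum of $\Psi^0$ is supported in $|q|\le C\la^2$.

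Define $D_n$ on $\F_n$ by
\[
D_n=\sum_{j=1}^n\Sigma(p_j)\quad(n\ne2),\qquad
D_2=\int_0^\infty\V_-U_\tau\V_+U_{-\tau}\,d\tau .
\]
Two triples among four legs have overlap at least two, so $D_2$ is bounded. It commutes with the total momentum. For $n=n_0,n_0+2,\dots$, let $\Psi_n$ solve the triangular system
\begin{equation}\label{branching}
i\dot\Psi_n=(L_0-i\la^2D_n)\Psi_n+\la\V_+\Psi_{n-2},
\end{equation}
with $\Psi_{n_0-2}=0$, $\Psi_{n_0}(0)=\Psi^0$, and $\Psi_n(0)=0$ for $n>n_0$. The proof has four steps.

\medskip\noindent\emph{Step 1.}
We show that all the $\Psi_n$ are regular, that they are diffuse and outgoing for $n>n_0$, and that
\begin{align}
\|\V_-\Psi_{n+2}+i\la D_n\Psi_n\|_2&\to0&&(n\ge n_0),\label{step1a}\\
\Big\|\V_+^*\Psi_{n+2}+i\la\sum_j\Sigma'(p_j)\Psi_n\Big\|_2&\to0&&(n>n_0).\label{step1b}
\end{align}

The family $\Psi_{n_0}$ is regular because $D_{n_0}$ is bounded. Suppose that $\Psi_n$ has the stated properties. With $D=D_{n+2}$, write $\Psi_{n+2}=\Xi+Y$, where
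\[
\Xi(s)=-i\la\int_0^sU_{s-r}\V_+\Psi_n(r)\,dr,\qquad
Y(s)=-\la^2\int_0^sU_{s-r}De^{-\la^2(s-r)D}\,\Xi(r)\,dr .
\]
Lemma \ref{lem:branch} applies to $\Xi$, term by term in $\sP$.

Since $D$ is a continuous multiplier, $[Y]\le C_n\|\Xi\|_\infty$ and $[\chi_\delta^{ij}Y]\le C_n\|\chi^{ij}_\delta\Xi\|_\infty$. So $Y$ is regular and diffuse. Next expand the exponential and use Minkowski's inequality. Both $\|\Gamma_SMY\|_2$ and $\sup_s\|\Gamma_SMU_\cdot Y(s)\|_{L^2(\R_+)}$ are bounded by
\[
\sum_{j\ge0}\frac{T^{j+1}}{j!}\,\sup_r\|\Gamma_SMD^{j+1}U_\cdot\,\Xi(r)\|_{L^2(\R_+)} .
\]
This tends to zero by dominated convergence, since $\Xi$ is outgoing. Thus $Y$ is outgoing, and it does not contribute to \eqref{step1a} or \eqref{step1b}.

It remains to evaluate $\V_-\Xi$ by \eqref{markov}. For $n=2$ all terms survive, and they give $-i\la D_2\Psi_2$. For $n\ne2$ the surviving terms are those in which the three derivatives of $\V_-$ act on the three variables just created by $\V_+$. They form the second quantization of the one-leg operator \eqref{sigmap}, which is $D_n$. This proves \eqref{step1a}, and the same argument with $\V_+^*$ proves \eqref{step1b}.

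\medskip\noindent\emph{Step 2.}
We show that there is $\vartheta=\vartheta(\beta,T)<1$ such that
\begin{equation}\label{tail}
\limsup_{\la\to0}\|\Psi_n\|_\infty\le C\vartheta^n\qquad\text{for all }n .
\end{equation}

For $n>n_0$ and $0\le\tau\le T$, put
\[
m_n(\tau)=\|\Psi_n(\tau/\la^2)\|^2,\qquad
f_n(\tau)=2\la^2\int_0^{\tau/\la^2}\Re\langle\Psi_n,D_n\Psi_n\rangle\,ds\ge0 .
\]
By \eqref{branching},
\[
\frac d{ds}\|\Psi_n\|^2=-2\la^2\Re\langle\Psi_n,D_n\Psi_n\rangle+2\la\Im\langle\V_+^*\Psi_n,\Psi_{n-2}\rangle .
\]
Let $n=n_0+2+2j$ with $j\ge1$. Then \eqref{step1b} and \eqref{optical} give, uniformly in $\tau$,
\[
m_n+f_n=f_{n-2}+o(1).
\]
Since $n\le6j$, we have $f_n'\le\gamma j\,m_n$ with $\gamma=12\max\Re\Sigma$. Hence
\[
f_n'\le\gamma j(f_{n-2}-f_n)+o(1),\qquad f_n(0)=0 .
\]
By regularity, $f_{n_0+2}\le C$. The functions $g_j=C(1-e^{-\gamma\tau})^j$ satisfy $g_j'=\gamma j(g_{j-1}-g_j)$. By induction and Gronwall's lemma, $f_n\le g_j+o(1)$. Therefore $m_n\le g_{j-1}+o(1)$, which proves \eqref{tail}.

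\medskip\noindent\emph{Step 3.}
We show that, for every $N\in n_0+2\mathbb N$,
\begin{equation}\label{normapprox}
\limsup_{\la\to0}\ \sup_{0\le t\le T/\la^2}
\Big\|e^{-itL}J\Psi^0-\sum_{n\le N}J\Psi_n(t)\Big\|_{\mc H}\le CN^8\vartheta^N .
\end{equation}

Put $\Psi=\sum_{n\le N}\Psi_n$. By \eqref{branching}, the residual $E=\mc L\Psi-i\dot\Psi$ equals
\[
E=\la\V_+\Psi_N+i\la^2D_N\Psi_N
+\la\sum_{n<N}\big(\V_-\Psi_{n+2}+i\la D_n\Psi_n\big)+\la\V_0\Psi+\mc R\Psi .
\]
Fix $t$ and a unit vector $\psi'\in\mc H$, and define $\Phi_n(s)$ as in Section \ref{sec:apriori} with $\psi=e^{itL}\psi'$. Differentiating $\langle e^{-isL}\psi,J\Psi(s)\rangle$ and using Lemma \ref{lem:gen}, we obtain
\[
\big\langle\psi',J\Psi(t)-e^{-itL}J\Psi^0\big\rangle=i\int_0^t\langle\Phi(s),E(s)\rangle\,ds .
\]
We estimate the five terms of $E$. For fixed $N$ and small $\la$ we have $\|\Phi_n\|\le2$ for $n\le N+2$.

By Proposition \ref{prop:apriori}, the first term contributes at most
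\[
CN^2\la\|A_+\Phi_{N+2}\|_2\|\Psi_N\|_2\le CN^8\|\Psi_N\|_\infty .
\]
The second contributes at most $CN\|\Psi_N\|_\infty$. The third tends to zero by \eqref{step1a} and the Cauchy--Schwarz inequality in time. The fourth is bounded by
\[
\sum_{n\le N}Cn^2\big(\la^{1/2}\|G_1\Phi_n\|_2\big)\big(\la^{1/2}\|G_2\Psi_n\|_2\big).
\]
The first bracket is bounded, by Proposition \ref{prop:apriori}. The second tends to zero for $n>n_0$, by Lemma \ref{lem:pairs}. For $n=1$ there is no such term. For $n=2$ the restriction $|q|\le C\la^2$ gives $\|G_2\Psi_2\|_\infty\le C\la$, so the bracket is $O(\la^{1/2})$. Finally, the fifth term contributes $O_N(\la|\log\la|)$, by Lemma \ref{lem:pairs}. All the estimates are uniform in $t$ and $\psi'$, and \eqref{tail} gives \eqref{normapprox}.

\medskip\noindent\emph{Step 4.}
Take the scalar product of the difference in \eqref{normapprox} with $JP$, where $P\in\F_{n_0}$ and $\|P\|\le1$. Use Lemma \ref{lem:gram}, and let $\la\to0$ and then $N\to\infty$. We find
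\begin{equation}\label{final}
\langle JP,e^{-itL}J\Psi^0\rangle-\big\langle P,e^{-t(iL_0+\la^2D_{n_0})}\Psi^0\big\rangle\to0,
\end{equation}
uniformly in $P$ and in $0\le t\le T/\la^2$. The convergence is also uniform in $\Psi^0$, since $\Psi^0$ was allowed to depend on $\la$. For $n_0=1$ we have $w=\bar\rho$ on the symbols of the operators $c_\sigma^*(g)$, and \eqref{final} is Theorem \ref{thm:green}.

Now let $n_0=2$, and denote by $\bar\zeta_\sigma,\zeta_\sigma$ the symbols of $c^*_\sigma,c_\sigma$. Then $A_\la(F)=JP$ with
\[
P=\la^{-2}\sum_\sigma\int dq\,dk\,F_\sigma(q/\la^2,k)\,\bar\zeta_\sigma(k+q)\zeta_\sigma(k),
\]
and
\[
\|P\|^2=\sum_\sigma\int d\kappa\,dk\,|F_\sigma(\kappa,k)|^2\,\bar\rho(k+\la^2\kappa)\rho(k).
\]
The symbols of this form are invariant under $L_0$ and $D_2$, because the numbers of particles of each spin are conserved.

We decompose with respect to the total momentum $q=\la^2\kappa$. On each fiber, $\la^{-2}L_0=\kappa\cdot\nabla\ve(k)+O(\la^2)$. For fixed $\tau$, the fibers of $\V_-U_\tau\V_+U_{-\tau}$ are norm continuous in $q$, as all multipliers are smooth. They are bounded by $C\langle\tau\rangle^{-5/4}$. So the fibers $D_2(q)$ are norm continuous too, and Theorem \ref{thm:boltz} follows from \eqref{final} once we show that $D_2(0)=\mc C$.

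On the fiber $q=0$, write $N(\varphi)=\sum_\sigma\int dk\,\varphi_\sigma(k)\bar\zeta_\sigma(k)\zeta_\sigma(k)$ with $\varphi$ smooth. The term of highest degree in the commutator with the interaction is
\[
\V_+N(\varphi)=-\int dk_1dk_2dk_3\,\Delta\varphi\;\mu,\qquad
\mu=\bar\zeta_\uparrow(k_1)\zeta_\uparrow(k_3)\bar\zeta_\downarrow(k_2)\zeta_\downarrow(k_4),
\]
and $U_\tau\mu=e^{-i\tau\Omega}\mu$. The operator $\V_-$ collects the terms with three contractions in the commutator of the interaction with $\mu$. Contracting all four legs would give
\[
B=\bar\rho_1\bar\rho_2\rho_3\rho_4-\rho_1\rho_2\bar\rho_3\bar\rho_4 .
\]
Leaving leg $j$ uncontracted replaces $\rho_j$ by $\bar\zeta\zeta$ and $\bar\rho_j$ by $-\bar\zeta\zeta$, with the momentum and spin $\sigma_j$ of that leg. Therefore
\[
\langle\psi,D_2(0)\varphi\rangle_{\mc K}
=-\int_0^\infty d\tau\int dk_1dk_2dk_3\,e^{-i\tau\Omega}\,\Delta\varphi
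\sum_{j=1}^4\rho_j\bar\rho_j\frac{\partial B}{\partial\rho_j}\,\ov{\psi_{\sigma_j}(k_j)} .
\]
The exchange $(k_1,k_2)\leftrightarrow(k_3,k_4)$ reverses the signs of $\Omega$, of $\Delta\varphi$, and of the sum over $j$. We may thus replace $e^{-i\tau\Omega}$ by $\cos\tau\Omega$, and the time integral becomes $\pi\delta(\Omega)$. With $z_j=\rho_j/\bar\rho_j=e^{-\beta\ve(k_j)}$, we have
\[
B=\bar\rho_1\bar\rho_2\bar\rho_3\bar\rho_4\,(z_3z_4-z_1z_2),\qquad
\rho_j\bar\rho_j\frac\partial{\partial\rho_j}=z_j\frac\partial{\partial z_j}.
\]
Hence the sum over $j$ equals $-\rho_1\rho_2\bar\rho_3\bar\rho_4\,\ov{\Delta\psi}$, up to $\Omega$ times a smooth function. This gives \eqref{coll}. In particular $\mc C$ is bounded, and both theorems are proved. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:free}]
The propagator is a product of two one-dimensional Bessel kernels. Van der Corput's lemma \cite[Chapter VIII]{stein} gives
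\begin{equation}\label{sup}
\sup_x|u_\tau(x)|\le C\langle\tau\rangle^{-2/3}.
\end{equation}
For a set $S$ of legs, $\Gamma_SU^S_\tau\Gamma_S^*$ is multiplication by a function of the total momentum of $S$. By the $TT^*$ argument, the square of $a_{\Gamma_S}(r)$ on each fiber is at most the integral of the modulus of this function over $|\tau|\le r$. Bounded multipliers can be ignored in (i) and (ii), since they commute with $U_\tau$. The bound $a_A(r)\le\|A\|r^{1/2}$ is trivial.

\medskip\noindent\emph{Pairs.}
In one dimension,
\[
2\sin(\tfrac q2+\varphi)+2\sin(\tfrac q2-\varphi)=4\sin\tfrac q2\cos\varphi .
\]
The function associated with a pair is therefore $\prod_\nu J_0(4\tau\sin\frac{q^\nu}2)$, where $J_0$ is the Bessel function. It is bounded by $C\prod_\nu\langle\tau|q^\nu|\rangle^{-1/2}$. The integral $\Lambda_r(q)$ of its modulus over $|\tau|\le r$ satisfies
\begin{equation}\label{pair}
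\Lambda_r(q)\le C\min\bigg\{\Big(\frac r{|q|}\Big)^{1/2},\ \frac{\log(2+r)}{(|q^1||q^2|)^{1/2}}\bigg\}.
\end{equation}
This proves (ii).

\medskip\noindent\emph{Triples.}
The function associated with a triple, with translations of the legs inserted, is a product of two one-dimensional integrals
\[
s_\tau(k)=\int\frac{dp_1dp_2}{(2\pi)^2}\,e^{i(y_1p_1+y_2p_2)}\,e^{-2i\tau(\sin p_1+\sin p_2+\sin(k-p_1-p_2))}.
\]
We claim that, uniformly in $k$,
\begin{equation}\label{triple}
|s_\tau(k)|\le C\langle y\rangle^C\langle\tau\rangle^{-5/8}.
\end{equation}
We may assume that $\tau\ge1$. Put $q=p_1+p_2\in[0,2\pi]$ and $z=4\tau\sin\frac q2$. The integral at fixed $q$ is a Bessel function of $z$, of order $y_1-y_2$, times a phase. It is bounded by $C\langle y\rangle^C\langle z\rangle^{-1/2}$. Hence the region $\sin\frac q2\le\delta$ contributes at most $C\langle y\rangle^C\tau^{-1/2}\delta^{1/2}$.

For $z\ge1$ the Bessel function equals $\sum_\pm e^{\pm iz}b_\pm(z)$, with
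\[
|b_\pm(z)|+z|b_\pm'(z)|\le C\langle y\rangle^Cz^{-1/2}.
\]
In the region $\sin\frac q2\ge\delta\ge1/\tau$ we thus have oscillatory integrals with phases
\[
\psi_\pm(q)=\pm4\sin\tfrac q2-2\sin(k-q).
\]
The supremum and the total variation of their amplitudes are at most $C\langle y\rangle^C(\tau\delta)^{-1/2}$. The two frequencies $\frac12$ and $1$ are different, so the first four derivatives of $\psi_\pm$ determine $\cos(k-q)$ and $\sin(k-q)$ linearly. It follows that $\sum_{j=1}^4|\psi_\pm^{(j)}|\ge c>0$. Van der Corput's lemma bounds this region by $C\langle y\rangle^C(\tau\delta)^{-1/2}\tau^{-1/4}$. The choice $\delta=\tau^{-1/4}$ gives \eqref{triple}.

The product of two factors \eqref{triple} is $O(\langle\tau\rangle^{-5/4})$. This proves the first part of (i), and (iii) for overlap three.

Now let $\{i,j\}$ intersect $S$, and fix the total momentum of $S$ and the momenta of the spectators. The support of $\chi_\delta^{ij}$ is contained in two strips. In each of them, one component of the momentum of one leg of $S$ is confined to an interval of length $2\delta$. Take this leg as the third one in $s_\tau$, and set $y=0$. Then $q$ is confined to such an interval, and the corresponding factor is at most $C\delta^{1/2}\langle\tau\rangle^{-1/2}$. The other factor obeys \eqref{triple}. Their product $C\delta^{1/2}\langle\tau\rangle^{-9/8}$ is integrable, and the second part of (i) follows.

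\medskip\noindent\emph{The remaining overlaps.}
For overlap two, \eqref{ov2} and \eqref{sup} give $\|K_\tau\|\le C\langle\tau\rangle^{-4/3}$.

For the other two cases we use Plancherel's theorem in time. The part of the convolution with $\tau\in I$ has norm at most
\[
\sup_{\|f\|=\|g\|=1}\int_I|\langle g,K_\tau f\rangle|\,d\tau .
\]
For overlap zero this is bounded uniformly in $I$, by \eqref{ov0}, the Cauchy--Schwarz inequality and (i).

For overlap one, take $I=[r,2r]$ with $r\ge1$. Let $\hat q$ and $\hat q'$ be the momenta conjugate to $x$ and $x'$ in \eqref{ov1}. The fiberwise estimate for pairs reads
\[
\int_I\big\|\Lambda_r(\hat q)^{-1/2}\,\Gamma_{S\setminus S'}U_\tau^{S\setminus S'}f\big\|^2d\tau\le\|f\|^2,
\]
and the same holds for $g$, with $\hat q'$ and the pair $S'\setminus S$. So it is enough to bound
\[
\big\|\Lambda_r(\hat q')^{1/2}\,u_\tau(x-x'+y)\,\Lambda_r(\hat q)^{1/2}\big\|,\qquad\tau\in I .
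\]
At a fixed value of $\hat q+\hat q'$, the middle factor is a convolution on $\T^2$ with a function of modulus one. Its norm from $L^1$ to $L^\infty$ is one, and its norm on $L^2$ is at most $Cr^{-2/3}$ by \eqref{sup}. By interpolation, its norm from $L^{6/5}$ to $L^6$ is at most $Cr^{-2/9}$. Since $(|q^1||q^2|)^{-3/4}$ is integrable, \eqref{pair} gives
\[
\|\Lambda_r^{1/2}\|_{L^3}^2\le C\log(2+r).
\]
By H\"older's inequality, the norm in question is at most $Cr^{-2/9}\log(2+r)$. The interval $\tau\le1$ contributes at most one. Summing over $r=2^jR$ completes the proof of (iii).
\end{proof}

\end{document}
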